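\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}

\title{Dynamic Disk Range Reporting and Nearest Neighbor Searching\\ with Near-Logarithmic Worst-Case Updates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a set of $n$ points in the plane that changes by insertions and deletions. We give a deterministic data structure that reports the $k$ points in a query disk of arbitrary radius, or the $k$ nearest or farthest neighbors of a query point, in optimal $O(\log n+k)$ time. For any constant $\epsilon>0$, each update takes $O(\log^{1+\epsilon}n)$ time in the worst case, and the space is $O(n\log^\epsilon n)$. The best published structure for disk reporting has $O(\log^2n/\log\log n+k)$ query time and $O(\log^{5+\epsilon}n)$ amortized deletion time. For a single nearest neighbor, the corresponding bounds are $O(\log^2n)$ and $O(\log^4n)$. Our method uses no shallow cuttings. It rests on certificates that exclude one of three separated regions from a query. We work on a real RAM with the standard quadtree operations.
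\end{abstract}

\section{Introduction}

Two basic proximity queries on a planar set $P$ of $n$ points ask for the $k$ points inside a given disk and for the $k$ points nearest to a given point. If $P$ is static, both can be answered in $O(\log n+k)$ time with linear space~\cite{AC09,CT16}. We study them under insertions and deletions.

The usual approach lifts the problem to planes in three dimensions. Agarwal and Matou\v{s}ek~\cite{AM95} obtained logarithmic nearest neighbor queries with $O(n^\epsilon)$ update time, and Chan~\cite{Ch10} made all operations polylogarithmic. After improvements by Kaplan et al.~\cite{KMRSS} and Chan~\cite{Ch20}, queries take $O(\log^2n)$ time and deletions $O(\log^4n)$ amortized time. (Faster deletions were announced in~\cite{Wa26}, whose arXiv version reports an error that invalidates them.) De Berg and Staals~\cite{BS23} extended this framework to $k$ nearest neighbors and disk reporting.

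Optimal queries with polylogarithmic updates have been published for two special cases. Iacono and Nekrich~\cite{IN25} treat nearest neighbors under insertions only, or with deletion times known in advance. Wang and Zhao~\cite{WZ25}, whose paper is our starting point, treat disks of one fixed radius.

\paragraph{Our result.}
We obtain optimal queries without either restriction, and bring the update time within a factor $\log^\epsilon n$ of logarithmic (Theorem~\ref{thm:main}). In the table below, the earlier update bounds are amortized and ours hold in the worst case.

\begin{center}\small
\begin{tabular}{llllll}
\hline
Queries & Source & Space & Query & Insertion & Deletion\\
\hline
nearest neighbor & \cite{Ch20} & $n$ & $\log^2n$ & $\log^2n$ & $\log^4n$\\
nearest neighbor & \cite{IN25} & $n$ & $\log n$ & $\log^{1+\epsilon}n$ & unsupported\\
disks, $k$ nearest & \cite{BS23} & $n\log n$ & $\frac{\log^2n}{\log\log n}+k$ & $\log^{3+\epsilon}n$ & $\log^{5+\epsilon}n$\\
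unit disks & \cite{WZ25} & $n\log n$ & $\log n+k$ & $\log^{3+\epsilon}n$ & $\log^{5+\epsilon}n$\\
disks, $k$ nearest & here & $n\log^\epsilon n$ & $\log n+k$ & $\log^{1+\epsilon}n$ & $\log^{1+\epsilon}n$\\
\hline
\end{tabular}
\end{center}

Unlike those papers, we assume a fixed bounding square and the operations customary for compressed quadtrees. Unlike~\cite{Ch20,BS23}, we do not handle arbitrary planes in three dimensions.

\paragraph{Our approach.}
Take three suitably separated regions and a circle that cuts off a few points of $P$ from each. Call these points \emph{guards}. We show that for every query, one of the regions contains no candidate other than its guards. This is an analogue of a bridge in the convex hull structure of Overmars and van Leeuwen~\cite{OL81a}.

Wang and Zhao use a grid to confine a unit disk to $O(1)$ cells. No grid does this for all radii, but guards do: if $P$ is divided into $T$ groups along a quadtree order, then $O(T)$ triples of regions exclude all but $O(1)$ groups from any query. Each triple has private guards. A deletion therefore damages only one of these certificates, however many Voronoi neighbors the point has.

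We treat guards as newly inserted points in a logarithmic method~\cite{BS80}; handling deletions by reinsertions is an idea of Chan~\cite{Ch10}. This reduces the problem to much smaller instances of itself. We then bootstrap, as Chan did for planar convex hulls~\cite{Ch01}. New guards are supplied in batches by a second structure, which has fast updates and slow queries.

\paragraph{Outline.}
Section~\ref{sec:pre} gives definitions and states a covering lemma, which Section~\ref{sec:cover} proves. Section~\ref{sec:guards} develops the certificates. Section~\ref{sec:main} derives the main theorem from three lemmas, proved in Sections~\ref{sec:reduce} and~\ref{sec:plan}. Section~\ref{sec:end} lists open questions.

\section{Preliminaries}\label{sec:pre}

All points of $P$ lie in $U=[0,1)^2$. We make the usual assumption that no four of them lie on a circle or a line. A \emph{dyadic square} is a set $[is,(i+1)s)\times[js,(j+1)s)$ with $i,j$ integers and $s$ a power of two. The \emph{Z-order} of $U$ is the order of a depth-first traversal of its complete quadtree. \emph{Intervals} always refer to this order; every dyadic square in $U$ is an interval.

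Our real RAM can compute floors, integer logarithms, and the first bit in which two numbers differ (see~\cite{HP11}). Dyadic squares and Z-order comparisons thus take constant time. Discarded records are recycled by real-time garbage collection~\cite{Ba78}. Throughout, $N$ exceeds a large constant and $L=\lceil\log_2N\rceil$.

A \emph{form} is a linear combination of $1$, $x$, $y$ and $x^2+y^2$. A \emph{top-$k$ query} gives a form $f$ and asks for the $k$ points of $P$ with the largest values of $f$, in any order. Ties are broken by adding $\xi x+\xi^2y$ to $f$, with $\xi$ infinitesimal. An algorithm is \emph{sign-based} if it accesses $f$ only by testing signs of linear functions of its coefficients.

\begin{observation}\label{obs:topk}
If top-$k$ queries take $O(\log n+k)$ time, then so do disk reporting and $k$-nearest and $k$-farthest neighbor queries.
\end{observation}
\begin{proof}
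Use $f(p)=\pm|p-q|^2$. For a disk centered at $q$, ask for $\lceil\log n\rceil$ nearest neighbors, and double this number until a point outside the disk appears or $P$ is exhausted~\cite{Ch00}.
\end{proof}

\subsection{Tripods}

\begin{definition}
A \emph{tripod} consists of three regions, its \emph{legs}, and a basis $g_0,g_1,g_2,g_3$ of the forms with $g_1+g_2+g_3=-1$. For $i=1,2,3$, the form $g_i$ is positive on leg $i$ and negative on the other two legs. Each leg is a disjoint union of $O(1)$ convex polygons with edges of slope $0$, $\pm1$ or $\infty$.
\end{definition}

\begin{observation}\label{obs:anchor}
Let $t_1<t_2<t_3$ be points on a line, and let $D_{ij}$ be the disk with diameter $t_it_j$. Three such polygonal regions are the legs of a tripod if they lie strictly inside $D_{12}$, strictly inside $D_{23}$, and strictly outside $D_{13}$, respectively.
\end{observation}
\begin{proof}
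Take the line as the $x$-axis. The quadratic Lagrange polynomials of $t_1,t_2,t_3$ are independent and sum to $1$. Replace $x^2$ by $x^2+y^2$ in them and negate. The resulting forms sum to $-1$. They are positive exactly inside $D_{12}$, inside $D_{23}$, and outside $D_{13}$, and each vanishes only on its circle. Put $g_0=y$.
\end{proof}

\begin{lemma}\label{lem:cover}
There is a constant $C$ with the following property. Given $T\ge2$ points of $U$, called \emph{marks}, we can compute in $O(T\log T)$ time $O(T)$ polygonal \emph{pieces} of constant complexity, each with $O(1)$ tripods, such that:
\begin{enumerate}
\item Every piece meets $O(1)$ of the intervals into which the marks divide $U$.
\item $U$ is partitioned into $O(T)$ intervals, called \emph{slots}, each covered by at most four pieces.
\item Among any $C+1$ pieces, there are three that lie in different legs of a tripod of one of them.
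\end{enumerate}
The incidences in (1) and (2) are computed as well.
\end{lemma}

\subsection{Scheduling}

We use two standard devices. The first is a variant of the counter game of Dietz and Sleator~\cite{DS87}.

\begin{lemma}\label{lem:cup}
Consider at most $N^3$ nonnegative counters, initially zero. In each round they receive increments totaling at most $u/2$, and possibly decrements. Then a largest counter is reduced by at least $u$ or reset to zero. No counter ever exceeds $4Lu$.
\end{lemma}
\begin{proof}
Let $\Phi=\sum_i2^{x_i/u}$, where the $x_i$ are the counters. Let $x$ be the largest counter before the last step of a round. Up to then the round has raised $\Phi$ by at most $2^{x/u}(\ln2)/2$. If $x\ge u$, the last step lowers $\Phi$ by at least $2^{x/u}/2$. If $x<u$, then $\Phi\le2N^3$. Hence $\Phi\le2N^3$ after every round, and no counter exceeds $(3L+1)u+u/2$.
\end{proof}

\begin{lemma}\label{lem:copies}
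Suppose that each update of a data structure has a \emph{price} of at most $M/4$ and takes time proportional to it. Suppose that the structure keeps its guarantees if the updates come in \emph{rounds} of total price at most $M$, each followed by an $O(M)$-time \emph{maintenance step}. Then the maintenance can be absorbed into the worst-case update times. We may assume that every round but the first has total price at least $M/2$.
\end{lemma}
\begin{proof}
Keep two copies, and divide the updates into epochs of total price between $M/4$ and $M/2$. During an epoch one copy serves all operations. The other performs a maintenance step and then replays the epoch's updates. At each update it advances by a large constant times the price, so it has caught up when the epoch ends. The copies then exchange roles. A round of either copy consists of two epochs.
\end{proof}

\section{Proving Lemma~\ref{lem:cover}: Pieces and their tripods}\label{sec:cover}

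The construction is related to balanced quadtrees~\cite{BEG94}. Let $K=1000$, and add the marks $(0,0)$ and $(\frac12,\frac12)$. Let $\rho(z)$ be the distance from $z$ to its second nearest mark. On $U$, the function $\rho$ is positive, $1$-Lipschitz, and at most $2$.

\subsection{Computing the pieces}

\paragraph{Squares.}
A \emph{Whitney square} is a maximal dyadic square in $U$ whose side $s$ and center $o$ satisfy $\rho(o)\ge Ks$. These squares partition $U$. Maximality gives $\rho(o)<(2K+1)s$, so
\begin{equation}\label{eq:whitney}
Ks/2\le\rho(z)\le3Ks\qquad\text{whenever }|z-o|\le Ks/2.
\end{equation}
A well-separated pair decomposition~\cite{CK95} yields, in $O(T\log T)$ time, $O(T)$ segments such that any two marks $u,v$ have a segment $u'v'$ with $|u-u'|,|v-v'|\le|u-v|/10$. For a segment of length $\ell$, we take as pieces the $O(1)$ Whitney squares within distance $K^4\ell$ of it whose sides lie between $\ell/K^4$ and $K^4\ell$. We evaluate $\rho$ by point location in the order-2 Voronoi diagram of the marks. The \emph{size} of such a piece is twice its side.

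\paragraph{Moats.}
Let $J$ be a proper subset of the marks with $|J|\ge2$. Let $\delta$ be the diagonal of its bounding box and $\Delta$ its distance to the other marks. Call $J$ an \emph{island} if $\Delta\ge K^2\delta$. Every island occurs as a component in Kruskal's algorithm for the Euclidean minimum spanning tree. So any two islands are nested or disjoint, there are $O(T)$ of them, and we can find them in $O(T\log T)$ time.

Fix $o\in J$ and powers of two $\alpha\in[8\delta,16\delta)$ and $\beta\in(\Delta/2K,\Delta/K]$. Let $B(s)$ be the $3\times3$ array of dyadic squares of side $s$ whose middle square contains $o$. The \emph{moat} of $J$ is $(B(\beta)\setminus B(\alpha))\cap U$. Its points $z$ satisfy $\alpha\le\|z-o\|_\infty\le2\beta$, so it contains no mark. The two diagonal lines through $o$ divide it into at most four pieces, each of \emph{size} $5\beta$. The size of any piece is at least its diameter and at most $1$.

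\paragraph{Properties (1) and (2).}
A Whitney square is an interval with at most one mark. A moat is a union of $O(1)$ intervals with no marks. This gives (1).

Let $z\in U$ and $\rho=\rho(z)$, and let $J$ be the set of marks within distance $K^2\rho$ of $z$. If $J$ has diameter at least $\rho/K$, then by~\eqref{eq:whitney} the segment of a diametral pair makes the Whitney square of $z$ a piece. Otherwise $\delta\le\sqrt2\rho/K$ and $\Delta\ge(K^2-2)\rho$, so $J$ is an island. Moreover $2\alpha<0.7\rho\le\|z-o\|_\infty\le2\rho<\beta$, so $z$ is in its moat. Thus the chosen squares and the moats cover $U$. Overlaying their $O(T)$ intervals gives the slots.

\subsection{Computing the tripods}

\paragraph{Distant pieces.}
Two pieces are \emph{distant} if their distance is at least $100$ times the larger size. Fix a reference point in each piece $A$, and let $w$ be the size of $A$. For each line of slope $0$, $\pm1$ or $\infty$ through that point, choose coordinates with the point as origin and the line as $y$-axis. Give $A$ the tripod with legs $A$, $U\cap\{x\ge4w\}$ and $U\cap\{x\le-4w\}$. Observation~\ref{obs:anchor} applies with $(t_1,t_2,t_3)=(-2w,2w,3+1/w)$, since $(x-t_2)(t_3-x)>2>y^2$ on the second leg.

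Consider three pairwise distant pieces. The triangle of their reference points has an angle of at least $60^\circ$, say at $A$. One of the four lines of $A$ splits this angle into two parts of at least $7.5^\circ$. As $\sin7.5^\circ>0.13$, the other two pieces lie on opposite sides of the line, at distance at least $12w$. So the three pieces lie in different legs.

\paragraph{Nested moats.}
Put the origin at the point $o$ of an island, and let $A$ be the moat piece in $\{|y|\le x\}$. The other three pieces are symmetric. Give $A$ the tripod with legs $\{\|z\|_\infty\le\alpha/4\}$, $A$, and $U\cap\{\|z\|_\infty\ge11\beta\}$. Observation~\ref{obs:anchor} applies with $(t_1,t_2,t_3)=(-\alpha/2,\alpha/2,10\beta)$, since $(x-t_2)(t_3-x)\ge4\beta x>y^2$ on $A$.

Let $J'\subsetneq J\subsetneq J''$ be islands. Since $\Delta'\le\delta$, the moat of $J'$ lies within distance $2\delta\le\alpha/4$ of $o$. Since $\delta''\ge\Delta$, the moat of $J''$ has $\ell_\infty$-distance at least $7\delta''>11\beta$ from $o$. So pieces of the three moats lie in different legs.

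\paragraph{Property (3).}
By~\eqref{eq:whitney}, Whitney squares that are not distant have sides within a factor of $6$. Each is therefore distant from all but $O(1)$ others, and any sufficiently large constant number of them includes three that are pairwise distant.

Any $17$ moat pieces come from at least five islands, of which three are nested or three are pairwise disjoint. Moats of disjoint islands with $\Delta\ge\Delta'$ are at distance at least $(1-6/K)\Delta\ge100\cdot5\Delta/K$, so their pieces are distant. This proves Lemma~\ref{lem:cover}.

\section{Guards}\label{sec:guards}

Fix an integer $b\ge6$. Consider a tripod, a sign $\sigma\in\{1,-1\}$, and sets $S_1,S_2,S_3\subseteq P$ with $S_i$ in leg $i$.

\begin{definition}
A \emph{cut} of $(S_1,S_2,S_3)$ is one of the following.
\begin{enumerate}
\item A form $\phi=\sigma g_0+c_1g_1+c_2g_2+c_3g_3$ such that each $S_i$ has between $b$ and $3b+2$ points with $\phi\ge0$. These points are its \emph{guards}.
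\item An index $i$ with $|S_i|<3b$. Its guards are all points of $S_i$.
\end{enumerate}
\end{definition}

A cut has at most $10b$ guards. A \emph{post} consists of a tripod, a sign, and $4L$ cuts of the first kind with disjoint guard sets. We build it one cut at a time. Its \emph{damage} is the number of its guards that have been deleted from $P$. To \emph{repair} a post, we replace the cut that has lost the most guards by a new cut. Whenever a new cut is of the second kind, the post keeps only that cut. It is then complete and \emph{closed}, and has damage zero forever.

A point is \emph{free} for a post if, for each of its cuts, the point belonged to $S_1\cup S_2\cup S_3$ and did not become a guard.

\begin{lemma}\label{lem:post}
Suppose that at most $N^3$ posts exist at a time. In each round their total damage grows by at most $b/16$, after which a most damaged post is repaired. Consider a complete post and a form $f=\sum_{l=0}^3a_lg_l$ with $\sigma a_0\ge0$. There are a \emph{rejected leg} and a \emph{threshold} $\theta$ such that:
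\begin{enumerate}
\item Every free point $p$ in the rejected leg has $f(p)\le\theta$.
\item Unless $\theta=-\infty$, at least $b$ undeleted guards of the post have $f\ge\theta$.
\end{enumerate}
For a closed post $\theta=-\infty$. Otherwise, the leg and $\theta$ are determined by the order of $12L$ linear functions of $f$, one of which is $\theta$. These functions change only at a repair.
\end{lemma}
\begin{proof}
Let $u=b/8$, and give each post the counter $\max(0,\text{damage}-4Lu)$. If it is positive, a repair removes at least $u$ units of damage. By Lemma~\ref{lem:cup}, no damage exceeds $8Lu=Lb$.

A closed post rejects the leg $i$ of its cut, which has no free point. Otherwise consider a cut $\phi$, and write $f=|a_0|\phi+\sum_{l=1}^3e_lg_l$. Each $e_l$ is linear in $f$. Choose distinct indices with $e_i\ge e_j\ge e_k$. Since $g_1+g_2+g_3=-1$,
\[
f=|a_0|\phi+(e_i-e_j)g_i+(e_k-e_j)g_k-e_j .
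\]
The first three terms are nonnegative at the cut's guards in leg $i$, and nonpositive at free points in leg $k$. Say that the cut votes for leg $k$ with value $-e_j$.

Reject a leg with at least $4L/3$ votes, and let $\theta$ be the least value among these votes. Then (1) holds. At least $4Lb/3-Lb\ge b$ undeleted guards have $f\ge\theta$.
\end{proof}

We will compute cuts by the next lemma. The existence statement in it is a case of the generalized ham-sandwich theorem~\cite{BHJ08,SZ10}.

\begin{lemma}\label{lem:balance}
For $i=1,2,3$, let $W_i$ be a multiset of at least $2b$ points in leg $i$, and let $v_i(f)$ be the $2b$-th largest value of $f$ on $W_i$. Suppose that, for every nonconstant form $f$, a sign-based algorithm finds points attaining these three values in time $t$. Then a form $\phi=\sigma g_0+\sum_{i=1}^3c_ig_i$ with $v_1(\phi)=v_2(\phi)=v_3(\phi)=0$ can be found in $O(t^4)$ time.
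\end{lemma}
\begin{proof}
Constants are combinations of $g_1,g_2,g_3$, so it suffices to achieve $v_1=v_2=v_3$ with $c_3=0$. For fixed $c_2$, the function $v_1-v_3$ is continuous, piecewise linear with finitely many pieces, and strictly increasing in $c_1$. It has a unique root $c_1(c_2)$. We claim that $v_2-v_3$ is strictly increasing along the piecewise linear curve $(c_1(c_2),c_2)$. It then has a unique root there as well.

Take the forms for $c_2<c_2'$ on this curve, each shifted by a constant so that $v_1=v_3=0$. Let $\psi$ be the second minus the first. Map each point to $(g_1,g_2,g_3)$, and view $\psi$ as an affine function on the plane $g_1+g_2+g_3=-1$. Since $v_1$ is unchanged, $\psi$ vanishes at a point $p_1$ in the convex hull of the image of $W_1$. Define $p_3$ likewise.

For $p$ in the image of $W_2$, there are unique $s$ and $\mu$ with $p+s(0,1,-1)=\mu p_1+(1-\mu)p_3$. If $s\ge0$, the left side has signs $(-,+,-)$. But the right side has a negative second coordinate if $0\le\mu\le1$, a positive first coordinate if $\mu>1$, and a positive third coordinate if $\mu<0$. Hence $s<0$ and $\psi(p)=-s(c_2'-c_2)>0$, which proves the claim.

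Now use parametric search~\cite{Me79}. To find $c_1(c_2)$, simulate the given algorithm at the unknown root, and resolve each test by running the algorithm at the zero of that test. This takes $O(t^2)$ time. All tests of this procedure are affine in $c_2$. Simulating it in the same way at the root in $c_2$ takes $O(t^4)$ time.
\end{proof}

\section{Dynamic range reporting}\label{sec:main}

Let $c$ be a sufficiently large absolute constant. For an integer $r\ge L$ with $r^{2c}\le N$, put
\[
b=r^c,\qquad H=\lceil L/\log r\rceil .
\]
Exponents written as $r^{O(1)}$ do not depend on $c$. All time bounds are worst-case. Guards will be supplied by a solution to the following problem, which we call a \emph{planner}.

\begin{problem}[Dynamic cuts]
Maintain an initially empty set $S$ of at most $N$ points under at most $N^2$ updates. Given a tripod and a sign, return a cut and its guards, where $S_i$ is the part of $S$ in leg $i$.
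\end{problem}

A planner has \emph{cost} $\Pi\ge L$ if updates take $O(\Pi)$ time and cuts take $O(b\Pi)$ time. It has \emph{overhead} $\omega\ge1$ if it uses $O(\omega)$ space per insertion performed so far.

\begin{lemma}\label{lem:reduce}
Suppose we have a planner of cost $\Pi$ and overhead $\omega$. Suppose that sets of at most $2r^5b$ points can be maintained with insertion time $I'$, deletion time $D'\le rI'/2$, space $s'$ per point, and sign-based top-$1$ queries in time $Q'\ge\log r$. Then $N$ updates, starting from the empty set, can be supported in $O(N(s'+H^2\omega))$ space with insertion and deletion times
\[
I=O(H(I'+\Pi)),\qquad D=O(H(I+D')).
\]
Top-$1$ queries are sign-based and take $O(HQ')$ time. If top-$k$ queries on the small sets take $O(\log r+k)$ time, then top-$k$ queries take $O(L+k)$ time.
\end{lemma}

\begin{lemma}\label{lem:fast}
If $\log r\ge\sqrt L$, there is a planner of cost $H^6L$ and overhead $H^6$.
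\end{lemma}

\begin{lemma}\label{lem:slow}
Suppose that sign-based top-$1$ queries can be supported with polylogarithmic query time, update time, and space per point. Then for $r=L$ there is a planner whose cost and overhead are polynomial in $L$.
\end{lemma}

The proofs occupy the next two sections. We first derive the main result.

\begin{theorem}\label{thm:main}
For every constant $\epsilon>0$, a set of $n$ points in $U$ can be maintained deterministically in $O(n\log^\epsilon n)$ space, with $O(\log^{1+\epsilon}n)$ worst-case time per insertion and deletion, so that top-$k$ queries take $O(\log n+k)$ worst-case time. The same query bound holds for disk range reporting and for $k$-nearest and $k$-farthest neighbors.
\end{theorem}
\begin{proof}
Global rebuilding removes the bound $N$ from Lemma~\ref{lem:reduce}. When $P$ has $n$ points, start an empty structure with $N=2n$. Apply the next $n/4$ updates to it as well, copying four old points into it with each. Then let it take over, and repeat. Sets of constant size are handled by brute force. We apply the lemma in three stages.

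\emph{Polylogarithmic top-$1$ queries.} Take $r=2^{\lceil\sqrt L\rceil}$ and the planner of Lemma~\ref{lem:fast}, and handle the small sets recursively. We show by induction that the update times, the top-$1$ time and the space per point are at most $A\log^6n$, for a constant $A\ge1$. For the small sets these quantities are $O(AL^3)$. Since $H=O(\sqrt L)$, Lemma~\ref{lem:reduce} bounds the new ones by $O(AL^4+L^5)$. This is at most $A\log^6n$ once $n$ exceeds a constant independent of $A$. Choose $A$ to cover smaller $n$.

\emph{Optimal queries.} Take $r=L$ and the planner of Lemma~\ref{lem:slow}, whose hypothesis we have just verified. For a small set, the hyperplanes $f(p)=f(q)$ divide the four-dimensional space of forms into faces. Store the sorted order of the set for each face. Point location among $m$ hyperplanes in fixed dimension takes $O(\log m)$ linear sign tests after polynomial preprocessing~\cite{DL76}. Rebuilding all of this at every update takes time polynomial in $L$. We obtain $O(\log n+k)$ query time, with polylogarithmic update time and space per point.

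\emph{Fast updates.} Let $\eta=\min(\epsilon,1)/8$. Take $r=2^{\lceil L^{1-\eta}\rceil}$, so that $H=O(L^\eta)$, and use Lemma~\ref{lem:fast}. Suppose that the small sets are kept in a structure with optimal queries, insertion time $O(\log^{1+\alpha}n)$, deletion time $O(\log^{1+\beta}n)$, and space $O(n\log^\gamma n)$. The logarithm of their size is $O(L^{1-\eta})$. Lemma~\ref{lem:reduce} gives optimal queries and the new exponents
\[
\bar\alpha=\max\{7\eta,(1-\eta)\alpha\},\quad
\bar\beta=\max\{\bar\alpha+\eta,(1-\eta)\beta\},\quad
\bar\gamma=\max\{8\eta,(1-\eta)\gamma\}.
\]
Starting from the second stage, a constant number of repetitions brings all three to at most $8\eta$. Observation~\ref{obs:topk} completes the proof.
\end{proof}

\section{Proving Lemma~\ref{lem:reduce}: Reduction to small sets}\label{sec:reduce}

An instance of the given structure for small sets is called a \emph{store}. Give insertions the price $I=H(I'+\Pi)$ and deletions the price $D=32H(I+D')$, and let $M=b(I+D')$. By Lemma~\ref{lem:copies} we may work in rounds, numbered from $0$. There are $O(1+NH/b)$ rounds, which is fewer than $N$.

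\subsection{The data structure}

\paragraph{Stamps.}
The \emph{stamp} of a point is the round in which it was inserted or most recently became a guard. A maintenance step will make at most two cuts. So at most $M/I+20b\le rb$ points are stamped in one round, and we keep a list of them.

\paragraph{Bags.}
Let $\lambda=r^5b$. A \emph{bag} is a partition of $U$ into intervals, kept in a persistent balanced tree. Each interval holds its points in a store and in a Z-ordered search tree. When an interval reaches $\lambda$ points, we fix their median and start stores for the two halves. Each of the next $\lambda/4$ insertions into the interval copies four old points to the new stores, which also receive all updates. The halves then replace the interval. Stores thus have at most $2\lambda$ points, and $m$ insertions create $O(m/\lambda)$ intervals.

A \emph{snapshot} of a bag is a version of its tree. The stores of a snapshot continue to receive deletions.

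\paragraph{Generations.}
For each \emph{level} $j=0,\ldots,H-1$ let $\tau_j=r^{j+3}$. Level $j$ has one \emph{generation} for every multiple $a\ge0$ of $\tau_j$, with \emph{cutoff} $t=a-2\tau_j$. The generation exists in rounds $[t,a+\tau_j)$. It is \emph{prepared} during $[a-\tau_j,a)$ and \emph{active} during $[a,a+\tau_j)$.

Each generation has a bag, which receives every point whose stamp $s$ is at least $t$. This happens immediately if $j=0$. Otherwise it happens at the end of round $s+\tau_{j-1}$, provided that the point still has that stamp. A point leaves all bags when it is deleted or stamped anew. In a bag of level $j\ge1$, every stamp is between $\tau_{j-1}$ and $3\tau_j$ rounds old. Hence each point is in $O(1)$ bags.

\paragraph{Shields.}
A generation $G$ of level $j$ with cutoff $t>0$ also gets a collection of posts, its \emph{shield}. In this case $j<H-1$, because $\tau_{H-1}\ge N$. The \emph{parent} of $G$ is the generation of level $j+1$ that is active when $G$ is. At the start of its preparation, $G$ takes a snapshot of its parent's bag. This snapshot holds every point with stamp in $[t',t)$, where $t'$ is the parent's cutoff. A bag has at most two snapshots at a time, so each point is in $O(1)$ stores.

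In the first half of its preparation, $G$ applies Lemma~\ref{lem:cover} and groups the slots into \emph{clusters} of $r^2$ consecutive slots. Its marks are the interval boundaries of the snapshot and the boundaries of the parent's clusters, if any. The latter are already known, as $\tau_j\le\tau_{j+1}/2$. Each piece thus meets $O(1)$ intervals of the snapshot and $O(1)$ clusters of the parent.

The parent's bag receives at most $3\tau_{j+1}rb=3r^j\lambda$ points. So the maximum number $T_j$ of slots at level $j$ satisfies $T_j=O(r^j+T_{j+1}/r^2)$, which gives $T_j=O(r^j)$. In particular, a shield of level $0$ has a single cluster. A bag of level $0$ receives at most $3r^4b<\lambda$ points and has a single store.

Each cluster lists the $O(r^2)$ pieces covering its slots. It has its own post for each tripod of these pieces and each sign. The cuts of these posts are made in the second half of the preparation. We allow each level one such cut every $H$ rounds. This suffices because $O(T_jL)\le\tau_j/(2H)$.

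All cuts of $G$, including repairs, come from a planner holding the points of $P$ that have not yet been guards in $G$. Thus the guard sets in a shield are disjoint. Each level has three planners, used by its generations in rotation. In the $\tau_j$ rounds after $G$ ends, its surviving guards are put back into its planner, $O(b)$ per round.

\paragraph{Tables.}
For a form $f$ and a tripod, we consult the post with $\sigma=1$ if $a_0\ge0$, and the other post otherwise. A piece of a cluster \emph{survives} if it is not contained in a leg rejected by a consulted post of the cluster. By Lemma~\ref{lem:cover}(3), at most $C$ pieces survive. The \emph{threshold of the cluster} is the largest threshold of its consulted posts.

By Lemma~\ref{lem:post}, the rejected legs, the survivors, and the linear function giving this threshold are constant on each face of an arrangement of $r^{O(1)}$ hyperplanes. We store them in a \emph{table} indexed by the faces. It is built in $r^{O(1)}\le b$ time and searched in $O(\log r)$ time~\cite{DL76}.

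\subsection{Updates}

An insertion adds the point to the $3H$ planners and to the bags of level $0$, in $O(I)$ time. A deletion removes the point from all planners and from $O(1)$ stores. It damages at most one post in each of at most $2H$ shields, and we keep the damages in a priority queue. This takes $O(D)$ time. A round has at most $M/D=b/(32H)$ deletions, so the damage grows by at most $b/16$, as Lemma~\ref{lem:post} requires.

A maintenance step does the following, in $O(M)$ time in total.
\begin{enumerate}
\item It repairs a most damaged post and makes one cut for a shield in preparation. It removes the new guards from their planners, stamps them, and rebuilds the two affected tables if their posts are complete. This takes $O(b(I+D'))$ time.
\item It adds the points that are due to each of at most $3H$ bags. This takes $O(H(M/I+b)(I'+L))=O(M)$ time.
\item It returns $O(b)$ points to a planner on each level, and advances each computation of pieces by $O(1)$ steps. This takes $O(Hb\Pi)$ time.
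\end{enumerate}

The stores use $O(Ns')$ space. Each planner receives $O(NH)$ insertions, so the planners use $O(NH^2\omega)$ space. This also bounds the lists of stamps and guards. Only levels with $\tau_j=O(1+NH/b)$ have shields, so the tables use $r^{O(1)}(1+NH/b)=O(N)$ space.

\subsection{Queries}

Let $G_j$ be the active generation of level $j$, with cutoff $t_j$. Then $t_0>t_1>\cdots$. Call a point \emph{$j$-old} if its stamp is less than $t_j$. Points that are not $0$-old are in the store of $G_0$. Points that are $j$-old but not $(j+1)$-old are in the snapshot taken by $G_j$. A $j$-old point was in the planner of $G_j$ from the start and has never been a guard in $G_j$. It is therefore free for every post of $G_j$ with a leg containing it.

Consider a top-$k$ query $f$, and let $m=\lfloor k/b\rfloor$. We process the levels with $t_j>0$ in increasing order. At level $j$ we have a list of clusters of $G_j$ that covers all $j$-old points of the answer. Initially it consists of the only cluster of $G_0$.

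We search the tables of the listed clusters. The $m$ clusters with the largest thresholds (all of them, if there are fewer) are \emph{heavy}, and the rest are \emph{light}. Consider a consulted post of a light cluster with threshold $\theta>-\infty$. This post and one post from each heavy cluster provide $(m+1)b>k$ distinct points of $P$ with $f\ge\theta$. So its rejected leg contains no $j$-old point of the answer. The same holds trivially for a closed post.

We keep all pieces of the heavy clusters and collect the distinct survivors of the light ones. While more than $C$ survivors remain, we apply Lemma~\ref{lem:cover}(3) to $C+1$ of them. The resulting tripod has a consulted post in a light cluster, and we discard the piece lying in its rejected leg. Each such step takes constant time.

We are left with $O(1+mr^2)$ pieces that cover all $j$-old points of the answer. We select the stores of the snapshot whose intervals meet these pieces. The clusters of $G_{j+1}$ that meet them form the next list.

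Including the store of $G_0$, we select $h=O(H(1+mr^2))$ distinct stores in $O(h\log r)$ time, and they contain the whole answer. For $k=1$ we query each of them, in $O(HQ')$ time in total. All steps are sign-based.

For general $k$ we use a comparison-based selection theorem of de Berg and Staals~\cite[Theorem~1]{BS23}: given $h$ sets that each support top-$k$ queries in $O(Q+k)$ time for all $k$, the $k$ largest elements overall can be found in $O(hQ+k)$ time. Each point occurs in $O(1)$ stores, so we request $O(k)$ elements, remove duplicates, and select the best $k$. The time is $O(L+Lr^2k/b+k)=O(L+k)$. This proves Lemma~\ref{lem:reduce}.

\section{Proving Lemmas~\ref{lem:fast} and~\ref{lem:slow}: The planners}\label{sec:plan}

\subsection{Reduction to deletion-only sets}\label{sec:blocks}

We use the worst-case logarithmic method~\cite{OL81b} with base $r$. For $0\le i\le2H$, divide the updates into consecutive windows of length $r^i$. When a window ends, take the points inserted during it that are still present. Build on them a four-level range tree of degree $r$, for the coordinates $x$, $y$, $x+y$ and $x-y$, with ties broken lexicographically. Keep each canonical subset in a deletion-only structure, called a \emph{block}.

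For $i\ge1$ this work is spread over the next $r^i$ updates. The first half builds the structure, and the second half catches up with the deletions. Later deletions are applied at once.

At any time, the past is partitioned into $O(rH)$ windows with finished structures. A leg is a disjoint union of $O(1)$ boxes in the four coordinates. So the part of $S$ in a leg is a disjoint union of $r^{O(1)}$ blocks, which we find in $r^{O(1)}$ time. Each inserted point enters $O(H^5)$ blocks. If a block needs $O(t)$ time per point to build and per deletion, an update takes $O(H^5(t+L))$ time.

\paragraph{Proving Lemma~\ref{lem:slow}.}
Use the given structure for the blocks. A top-$1$ query within a box then takes polylogarithmic time. To list the best $2b$ points of a leg, repeatedly take the best point over the current boxes and split its box at that point in the first coordinate. If some leg has fewer than $2b$ points, we have a cut of the second kind. Otherwise apply Lemma~\ref{lem:balance} with $W_i=S_i$. By general position, each leg has between $2b$ and $2b+2$ points with $\phi\ge0$, and we list them in the same way. Since $b=L^c$, everything is polynomial in $L$.

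\subsection{Fast blocks}

From now on $\log r\ge\sqrt L$, so $C^H=r^{O(1)}$.

\paragraph{Packets.}
A \emph{packet} is a deletion-only set of initially $m\le r^8b$ points. Lift them to $(x,y,x^2+y^2)$, so that forms become affine functions. Matou\v{s}ek~\cite{Ma92} showed that for $s\le\sqrt m$, one can partition $m$ points of $\mathbb R^3$ in deterministic $O(m\log m)$ time into $O(s)$ classes of size $O(m/s)$. Each class is enclosed in a simplex, and every plane crosses $O(s^{2/3})$ of the simplices. We take $s=b^{1/10}$ if $m\ge b^{1/5}$, and singleton classes otherwise.

The \emph{sample} of a packet is the multiset containing one undeleted point of each nonempty class, with multiplicity equal to the current class size. It has $O(b^{1/5})$ distinct points.

Let $Z$ be a conjunction of $r^{O(1)}$ inequalities of forms. The classes crossed by their planes contain $r^{O(1)}b^{29/30}$ points, and every other class lies inside or outside $Z$. So the sample gives the number of points in $Z$ with error $r^{O(1)}b^{29/30}$. These points can be listed in that much time plus their number.

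\paragraph{The tree.}
A block is a fixed tree. Let $P_u$ be the set of undeleted points below a node $u$. A node with at most $r^8b$ initial points is a leaf and holds them in one packet. At any other node, apply Lemma~\ref{lem:cover} to $r^2$ marks evenly spaced in the Z-order of $P_u$. Using the slots, assign each point to one piece containing it. The nonempty pieces become the $O(r^2)$ children. Each has $O(|P_u|/r^2)\le|P_u|/r$ points, so the depth is at most $H$.

Every internal node has a \emph{shield}. For each three children whose pieces lie in different legs of a tripod of one of them, the shield has a post of each sign. In a cut of such a post, $S_i$ consists of the points of the $i$-th child that have not yet been guards in this shield. The shield retains every cut made for it, including replaced ones, each with a packet of its guards. We will ensure that Lemma~\ref{lem:post} applies and that a shield has at most $r^{10}$ cuts.

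Fix a node $u$. Assign each point of $P_u$ to the highest node in the subtree of $u$ that has it in a packet. The points assigned to a node $w$ are those in its packets that pass a \emph{filter} of $r^{O(1)}$ inequalities. The filter requires $\phi<0$ for every cut $\phi$ at a proper ancestor of $w$ in this subtree that involves the child leading to $w$. It rejects everything if a cut of the second kind took that child. Let $W_u$ be the union, over the subtree, of the samples restricted by their filters.

\begin{lemma}\label{lem:view}
Given $u$ and $f$, a sign-based algorithm lists $r^{O(1)}$ nodes in $r^{O(1)}$ time with the following property. For every real $v$ such that at most $r^{11}b$ points of $P_u$ have $f\ge v$, all these points are assigned to listed nodes.
\end{lemma}
\begin{proof}
At an internal node $w$, consult the posts whose signs fit $f$, and let $\theta_w$ be their largest threshold. Each rejects one of its three children, so at most $C$ children are never rejected. We list nodes depth by depth, starting with $u$. For the $r^{11}$ listed nodes of the current depth with the largest $\theta_w$, list all children. For the other listed nodes, list the children that are never rejected. In total there are $O(HC^Hr^{13})=r^{O(1)}$ nodes.

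A node with $\theta_w\ge v$ has $b$ points with $f\ge v$. So each depth has at most $r^{11}$ such nodes, and those that are listed have all their children listed. If $\theta_w<v$, a point with $f\ge v$ in a rejected child is not free, so it is in a packet of $w$. The claim follows by induction along the path of the point.
\end{proof}

\begin{lemma}\label{lem:cut}
Suppose that each $S_i$ is a disjoint union of $r^{O(1)}$ sets, each obtained from some $P_u$ by imposing $r^{O(1)}$ inequalities that exclude at most $10r^{10}b$ points. Then a cut and its guards can be computed in $O(b)$ time.
\end{lemma}
\begin{proof}
Let $W_i$ be the union of the corresponding multisets $W_u$, restricted by the same inequalities. Its points belong to $S_i$, and it does not depend on any query form.

Let $f$ be nonconstant. Let $v$ be its $3b$-th largest value on $S_i$, or a number below all its values if $|S_i|<3b$. At most $3b+2$ points of $S_i$ have $f\ge v$, so at most $r^{11}b$ points of each $P_u$ do. By Lemma~\ref{lem:view}, we can list $r^{O(1)}$ packets that account for all points of $S_i$ and of $W_i$ with $f\ge v$. Hence for every $v'\ge v$, the numbers of points with $f\ge v'$ in $S_i$ and in $W_i$ differ by at most $r^{O(1)}b^{29/30}\le b$.

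If $|S_i|\ge3b$, it follows that $W_i$ has at least $2b$ points with $f\ge v$. If $|S_i|<3b$, the listed packets account for all of $W_i$. In both cases, sorting their filtered samples either finds $v_i(f)\ge v$ or shows that $|W_i|<2b$. This is sign-based and takes $r^{O(1)}b^{1/5}$ time.

If some $|W_i|<2b$, then $|S_i|<3b$, and we return a cut of the second kind. Otherwise Lemma~\ref{lem:balance} yields $\phi$ in $r^{O(1)}b^{4/5}$ time. Apply the above to $f=\phi$ and $v'=0$. Each $S_i$ has at least $b$ and at most $3b+2$ points with $\phi\ge0$. For either kind of cut, the packets list the guards in $r^{O(1)}b^{29/30}+O(b)=O(b)$ time.
\end{proof}

The lemma applies to the cuts requested from the planner, with $u$ ranging over roots of blocks. It also applies to the cuts of a shield, with $u$ a child and one inequality for each earlier cut involving that child. (If a cut of the second kind has taken the child, then $S_i$ is empty.) Such a cut uses only the shields of proper descendants.

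\subsection{Construction and deletions}

For a block of $m$ points, the tree and its leaf packets take $O(mHL)$ time to build. We then build the shields bottom-up. Each needs $O(r^6L)$ cuts, at $O(bL)$ time per cut including its packet. Each depth has at most $m/(r^8b)$ internal nodes, so this adds $O(mH)$ time. The space is $O(mH)$.

A deletion removes the point from $O(H)$ packets and damages at most $3H$ posts. This takes $O(HL)$ time. Apply Lemma~\ref{lem:copies} with price $48HL$ and $M=bL$. The damage then grows by at most $b/16$ per round. Each maintenance step repairs a most damaged post of the block, so Lemma~\ref{lem:post} applies.

It remains to bound the number of cuts in a shield. Divide the rounds into periods of $r^8$ rounds. For each node, count the repairs made there since its latest renewal began. At the start of each period, choose a node with the largest count and \emph{renew} it: build a new shield from scratch, one cut per maintenance step. The new posts take part in the repairs, but the new shield is ignored by filters and by Lemma~\ref{lem:view} until it replaces the old one at the end of the period.

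By Lemma~\ref{lem:cup} with $u=2r^8$, no count exceeds $8Lr^8$. So a shield never has more than $(8L+2)r^8\le r^{10}$ cuts.

A block therefore takes $O(HL)$ time per point and per deletion, and $O(H)$ space per point. By Section~\ref{sec:blocks} and Lemma~\ref{lem:cut}, the planner has cost $H^6L$ and overhead $H^6$. This proves Lemma~\ref{lem:fast}.

\section{Concluding remarks}\label{sec:end}

With $k=1$, Theorem~\ref{thm:main} answers nearest neighbor and disk emptiness queries in $O(\log n)$ time. Thus the time bounds that Wang and Zhao~\cite{WZ25} proved in the amortized sense for unit-disk emptiness hold in the worst case for all radii, at the price of a factor $\log^\epsilon n$ in space.

Our method does not reach $O(\log n)$ update time or linear space, because each use of Lemma~\ref{lem:reduce} multiplies the query time by a constant. It is natural to ask for a deterministic structure with those bounds in the worst case. One may also ask whether Lemma~\ref{lem:cover}, which relies on the points lifting to a paraboloid, has a substitute for arbitrary points in three dimensions.

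\end{document}
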